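# Reed–Solomon Tanner codes of optimal rate on Ramanujan graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kopparty and Tamo constructed expander codes with Reed–Solomon local codes of any rate $r$ and global rate at least $r^{2m+1}/(2m+1)!$. Their graphs have degree $n^{1/(m+1)}$, and their alphabet has size at least the block length $n$. We obtain global rate $r^2-O(\Delta^{-1/2})$ on explicit Ramanujan graphs of constant degree $\Delta$, over a constant alphabet. This is optimal up to the error term. We also obtain the optimal rate $r^3-o(1)$ on the coset complexes of Dinur, Liu and Zhang, and multiplicative locally testable codes of rate at least $r^4-o(1)$. The main tool is an interpolation theorem for systems $w^{(q)}=A(u)w$ whose degree bound is independent of the number of unknowns.

## 1. Introduction

A Tanner code on a bipartite graph places symbols on the edges and requires the symbols at each vertex to lie in a local code. If the local codes have rate $r$, counting constraints gives global rate at least $2r-1$ [Ta, SS]. Reed–Solomon (RS) local codes make the global code behave well under the coordinatewise product $*$. But the product satisfies nontrivial constraints only when $r\le 1/2$, where counting gives nothing.

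### Previous results

Kopparty and Tamo [KT] obtain, for all fixed $r\in(0,1)$ and $m\ge2$, RS Tanner codes on expanders with asymptotic rate at least $r^{2m+1}/(2m+1)!$ and relative distance at least $(1-r)^2$. They leave open constant degree, constant alphabet, Ramanujan expansion, a rate bound that does not decay with sparsity, and an extension to simplicial complexes.

The following is known for constant locality.

* Dinur, Liu and Zhang [DLZ] place RS codes on the edges of two-dimensional coset complexes. They prove constant rate for $r>2/3$ and polylogarithmic dimension below that.
* Golowich, Tamo and Zhu [GTZ] construct multiplicative Tanner codes of dimension and distance $n^{1-\varepsilon}$.
* Li, Li, Han and Liu [LLHL] use projective RS sheaves on arithmetic cubical complexes to obtain good quantum codes with linearly many non-Clifford gates. Their argument gives constant rate beyond constraint counting. From these sheaves, Gay and Jeronimo obtain multiplicative locally testable codes of constant rate and distance. For the latter work I rely on the account in [Li, §1.4].
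* Li [Li] constructs good locally testable codes with $C_1*C_2\subseteq C_3$ from lifted RS codes. For a sufficiently large locality $s$, the rate bound is $\frac34s^{-960}$ and the distance bound is $\Omega(s^{-6})$.

Thus good multiplicative codes of constant locality are already known to exist. What is new here, to my knowledge, is the **sharp rate**, attained on Ramanujan graphs with two RS constraints per symbol.

### Results

For a set $\Omega$ of field elements, $\mathrm{RS}_k(\Omega)$ denotes the evaluations on $\Omega$ of polynomials of degree less than $k$. Write $x_+=\max(x,0)$.

**Theorem 1.** Let $q\ge4$ be a power of $2$, let $\Delta=q^2+1$, and let $\Omega\subset\mathbb F_{q^4}$ be the group of $\Delta$-th roots of unity. There is an explicit infinite family of simple $\Delta$-regular bipartite graphs, with the edges at each vertex labelled bijectively by $\Omega$, with the following properties.

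For $1\le k_1,k_2\le\Delta$, let $C_{k_1,k_2}$ be the Tanner code over $\mathbb F_{q^4}$ with local code $\mathrm{RS}_{k_1}(\Omega)$ on the left and $\mathrm{RS}_{k_2}(\Omega)$ on the right. Put $r_i=k_i/\Delta$.

1. The graphs are Ramanujan: the normalized second singular value is at most $\lambda=2\sqrt{\Delta-1}/\Delta$.
2. The rate of $C_{k_1,k_2}$ is at least
$$\Big(r_1-\frac{22}{\sqrt\Delta}\Big)_+\Big(r_2-\frac{22}{\sqrt\Delta}\Big)_+ .$$
3. Its relative distance is at least $\delta(\delta-\lambda)$, where $\delta=\sqrt{(1-r_1)(1-r_2)}$.
4. The codes $C_k=C_{k,k}$ satisfy $C_k*C_l\subseteq C_{k+l-1}$ whenever $k+l-1\le\Delta$.

For every $r\in(0,1)$ and $\varepsilon>0$, this compares with [KT] as follows.

| | [KT] | Theorem 1 |
|---|---|---|
| rate bound | $r^{2m+1}/(2m+1)!-o(1)$ | $r^2-\varepsilon$ |
| distance bound | $(1-r)^2-o(1)$ | $(1-r)^2-\varepsilon$ |
| degree $\Delta$ | $\Theta(n^{1/(m+1)})$ | $O(\varepsilon^{-2})$ |
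| alphabet size | at least $n$ | $O(\varepsilon^{-4})$ |
| singular value bound | $O(\Delta^{-1/(2m)})$ | $2\sqrt{\Delta-1}/\Delta$ |

Since $r^2>2r-1$, the rate also beats the counting bound when $r>1/2$ and $\Delta$ is large. The case $t=2$ of the next theorem shows that $r^2$ is optimal among all simple regular bipartite graphs.

**Theorem 2.** Consider a pure $t$-partite simplicial complex of dimension $t-1$ in which each codimension-one face lies in exactly $\Delta$ top faces. Place symbols on the top faces. At each codimension-one face that misses part $j$, impose an MDS code of dimension $r_j\Delta$. The resulting code has rate at most $r_1\cdots r_t+t/(4\sqrt\Delta)$.

The lower bound extends to any number of polynomial one-parameter subgroups, provided their parametrizations are twisted by different powers of Frobenius.

**Theorem 3.** Let $q\ge3$ be a prime power, $t\ge2$ and $Q=q^t$. Let $\varphi$ be the automorphism $x\mapsto x^q$ of $\mathbb F_Q$. For $i\in\mathbb Z/t$, let $\gamma_i\in \mathrm{GL}_N(\mathbb F_Q[X])$ satisfy $\gamma_i(x+y)=\gamma_i(x)\gamma_i(y)$ on $\mathbb F_Q$. Suppose the entries of $\gamma_i^{\pm1}$ have degree at most $d$, where $d\ge1$.

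Let $G\le\mathrm{GL}_N(\mathbb F_Q)$ contain all the $\gamma_i(x)$, and let $k=rQ\le Q$. Then the code
$$\big\{f:G\to\mathbb F_Q\ :\ \big(x\mapsto f(\gamma_i(\varphi^{-i}x)\,g)\big)\in \mathrm{RS}_k(\mathbb F_Q)\ \text{ for all } i \text{ and } g\big\}$$
has rate at least $(r-5td/q)_+^t$.

On the complexes of [DLZ], Theorems 2 and 3 give rate $r^3\pm O(Q^{-1/3})$ for every $r$ (Corollary 7). Finally, we can add local testability.

**Theorem 4.** For $q$ and $\Delta$ as in Theorem 1, there are explicit codes $L_1\subseteq\dots\subseteq L_\Delta$ over $\mathbb F_{q^4}$, of arbitrarily large common length, with $L_k*L_l\subseteq L_{k+l-1}$ whenever $k+l-1\le\Delta$. For $r=k/\Delta$, the code $L_k$ has rate at least $(r-66/\sqrt\Delta)_+^4$ and relative distance at least $(1-r)^2(1-r-\lambda)$.

If $r\le\frac12-\beta$ with $\beta>0$, and $\Delta\ge256\beta^{-4}$, then $L_k$ has a $\Delta^2$-query test that accepts all codewords. It rejects any word $f$ with probability at least $\frac{\beta^2}{128\Delta}\operatorname{dist}(f,L_k)$, where the distance is relative.

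Unlike the codes of [KT], ours are not subcodes of one long RS code. We do not determine the rate of their particular codes, or of the untwisted codes of [DLZ].

### Method and credit

We realize the vertices of the graph as rational curves on a surface, and the edges as intersection points. The surface is a cover of the plane of the kind introduced by Lang [La]. We show that its fibres can be interpolated by functions of bounded degree, however large the fibres are. The code on the cover then has almost the same rate as a code on the plane.

The geometry is modelled on Drinfeld's shtukas and on the supersingular locus of a Hilbert modular surface [BG], in the spirit of [TVZ]. The interpolation proof is an elementary version of the use of Frobenius to prove global generation [Sm, Ke]. Its derivative estimate resembles those in Stepanov's method. All the rate bounds are proved from scratch.

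## 2. Interpolation on Lang covers

Let $K$ be the algebraic closure of $\mathbb F_p$, and let $q\ge3$ be a power of $p$. For a matrix or vector $M$ over a commutative $K$-algebra, $M^{(q)}$ denotes its entrywise $q$-th power. This operation respects sums and matrix products.

Let $R$ be either $K[u_1,\dots,u_m]$ or $K[u_1^{\pm1},\dots,u_m^{\pm1}]$. A monomial $u^\alpha$ has degree $|\alpha|=\sum_i|\alpha_i|$. The degree of an element or a matrix is the largest degree of a monomial occurring in it. We use the same convention in one variable $X$.

Fix $A\in\mathrm{GL}_N(R)$ such that $A$ and $A^{-1}$ have degree at most $d$. With $w=(w_1,\dots,w_N)^T$, put
$$B=R[w_1,\dots,w_N]\big/\big(w^{(q)}-Aw\big).$$

A *point* is a solution $(u,w)$ of $w^{(q)}=A(u)w$ over $K$, with all $u_i\ne0$ in the Laurent case. It *lies over* its coordinate $u\in K^m$.

A *curve* is a $K$-algebra homomorphism $\psi:B\to K[X]$, or $\psi:B\to K[X^{\pm1}]$ in the Laurent case. Equivalently, it is a solution of the system over that ring. It has *degree at most $e$* if $\deg\psi(u_i)\le e$ for all $i$. In the Laurent case each $\psi(u_i)$ is a unit, hence a monomial. So in both cases $\deg\psi(b)\le e\deg b$ for $b\in R$.

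**Theorem 5.** Let $\Psi$ be a finite set of curves of degree at most $e$, and put
$$D=em(3d+2).$$
Let $F$ be a finite set of points lying over the same $a\in K^m$. Then every function $F\to K$ is the restriction of some $h\in B$ satisfying $\deg\psi(h)\le D$ for all $\psi\in\Psi$.

The essential feature is that $D$ does not depend on $N$.

*Proof.* By linearity it suffices to treat a $\{0,1\}$-valued function. Choose any $f\in B$ that restricts to it. We will replace $f$ by a high power $h^P$ with the same values on $F$.

**Step 1: Taylor expansion.** Let $\sigma=(\sigma_1,\dots,\sigma_m)$ be new variables. Define $\tau:R\to R[[\sigma]]$ by $u_i\mapsto u_i+\sigma_i$. For $b\in R$, the coefficient of $\sigma^\alpha$ in $\tau(b)$ has degree at most $\deg b+|\alpha|$. In particular,
$$\tau(A^{-1})=\sum_\mu S_\mu\sigma^\mu,\qquad \deg S_\mu\le d+|\mu|.$$

Define matrices $U_\alpha$ over $R$ by $U_0=I$ and
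$$U_\alpha=\sum_{\mu+q\nu=\alpha}S_\mu\,U_\nu^{(q)}A\qquad(\alpha\ne0).\tag{1}$$
This is a valid recursion because $|\nu|<|\alpha|$. The identity also holds at $\alpha=0$. Hence $U=\sum_\alpha U_\alpha\sigma^\alpha$ satisfies $\tau(A)U=U^{(q)}A$. In $B[[\sigma]]$ we get
$$(Uw)^{(q)}=U^{(q)}Aw=\tau(A)\,Uw.$$
So $w\mapsto Uw$ extends $\tau$ to a $K$-algebra homomorphism $B\to B[[\sigma]]$. For $g\in B$, write $\tau(g)=\sum_\alpha g_\alpha\sigma^\alpha$. Then $g_0=g$.

**Step 2: degrees of the Taylor coefficients.** Put $c=3d+1$. We claim that
$$\deg U_\alpha\le c|\alpha|-d\qquad(\alpha\neq0).$$
The term of (1) with $\nu=0$ has degree at most $2d+|\alpha|\le c|\alpha|-d$. By induction, a term with $\nu\ne0$ has degree at most
$$2d+|\mu|+q(c|\nu|-d)\ \le\ c|\alpha|-(q-2)d\ \le\ c|\alpha|-d.$$
This proves the claim. In particular, $\deg U_\alpha\le c|\alpha|$ for all $\alpha$.

Choose $s$ so that $f$ is represented by a polynomial of degree at most $s$ in $w$, with coefficients in $R$ of degree at most $s$. Expand $\tau(f)$. Every term of $f_\alpha$ is a product of

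* a monomial in $w$ of degree at most $s$,
* an element of $R$ of degree at most $s+|\alpha^0|$, and
* one entry from each of some matrices $U_{\alpha^1},U_{\alpha^2},\dots$,

where the multi-indices satisfy $\alpha^0+\alpha^1+\dots=\alpha$. The factors from $R$ have total degree at most $s+c|\alpha|$. Consequently there is a constant $s'$, depending on $f$ and $\Psi$ but not on $\alpha$, such that
$$\deg\psi(f_\alpha)\le s'+ec|\alpha|\qquad(\psi\in\Psi).\tag{2}$$

**Step 3: projection onto $P$-th powers.** Let $P>s'$ be a power of $q$, and let $J=\{0,\dots,P-1\}^m$. Define a $K$-linear map $\Pi:B\to B$ by
$$\Pi(g)=\sum_{\alpha\in J}(a-u)^\alpha g_\alpha .$$

We show that every $\Pi(g)$ is a $P$-th power. For $b\in B$ we have $\tau(b^P)\equiv b^P$ modulo $(\sigma_1^P,\dots,\sigma_m^P)$, and therefore $\Pi(b^Pg)=b^P\Pi(g)$. For $\nu\in J$, the binomial theorem gives $\Pi(u^\nu)=a^\nu$.

Iterating $w=A^{-1}w^{(q)}$ gives $w=Mw^{(P)}$ for a matrix $M$ over $R$. So $B$ is spanned over $R$ by $P$-th powers. Also, every monomial of $R$ is a $P$-th power times some $u^\nu$ with $\nu\in J$. Since $K$ is perfect, each $g\in B$ can be written as $\sum_{\nu\in J}u^\nu b_\nu^P$. Then
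$$\Pi(g)=\sum_{\nu\in J} a^\nu b_\nu^P=\Big(\sum_{\nu\in J}(a^\nu)^{1/P}b_\nu\Big)^P .$$

**Step 4: taking the root.** Write $\Pi(f)=h^P$. At a point over $a$, only the term $\alpha=0$ of $\Pi(f)$ survives. Thus $h^P=f$ on $F$. Since $f$ is $\{0,1\}$-valued there, $h=f$ on $F$. Finally, (2) gives
$$P\deg\psi(h)=\deg\psi(\Pi f)\le s'+e(c+1)m(P-1)<P(D+1).$$
Hence $\deg\psi(h)\le D$. ∎

**Corollary 6.** Keep $\Psi$ and $D$ as above. Let $Z\subset K^m$ be finite, and let $E$ consist of exactly $M$ points over each $a\in Z$. There are $h_1,\dots,h_M\in B$ such that:

* $\deg\psi(h_l)\le D$ for all $l$ and all $\psi\in\Psi$;
* if $b_1,\dots,b_s\in R$ are linearly independent as functions on $Z$, then the $sM$ products $b_ih_l$ are linearly independent as functions on $E$.

*Proof.* Let $V\subseteq K^E$ be the space of restrictions of those $h$ that satisfy the degree bounds. For $a\in Z$, consider the determinant of the values of $(h_1,\dots,h_M)\in V^M$ at the $M$ points over $a$. By Theorem 5 it is a nonzero polynomial on $V^M$. Since $K$ is infinite, one tuple makes all these determinants nonzero.

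For that tuple, a relation $\sum_l\big(\sum_i c_{il}b_i\big)h_l=0$ on $E$ forces every inner sum to vanish at every $a\in Z$. So all $c_{il}=0$. ∎

Our codes are solution spaces of linear equations over a finite field. Extending scalars to $K$ does not change their dimension, so it suffices to exhibit independent $K$-valued codewords.

## 3. Proof of Theorem 1

### The graph and the code

Put $Q=q^2$, so that $\Omega=\{\zeta:\zeta^{Q+1}=1\}\subset\mathbb F_{Q^2}$. Let $\ell\ge2$ be even, let $\theta$ generate the field $\mathbb F_{Q^\ell}$ over $\mathbb F_Q$, and let $G=\mathrm{SL}_2(\mathbb F_{Q^\ell})$. For $\zeta\in\Omega$ put
$$g(\zeta)=\frac1{\sqrt{1+\theta}}\begin{pmatrix}1&\zeta\\ \theta\zeta^{-1}&1\end{pmatrix}.$$
In characteristic $2$ these are $\Delta$ distinct involutions in $G$.

We use Morgenstern's theorem [Mo, Theorem 5.13]: *the Cayley graph of $G$ with these generators is connected and non-bipartite, and all its eigenvalues other than $Q+1$ have absolute value at most $2\sqrt Q$.* (He writes the norm-one elements $\zeta$ in an $\mathbb F_Q$-basis of $\mathbb F_{Q^2}$.)

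Our graph is the bipartite double cover, so item 1 holds. Its edges are the pairs $(\zeta,\xi)\in\Omega\times G$. Such an edge joins the left vertex $\xi$ to the right vertex $\eta=g(\zeta)\xi$. The block length is $n=\Delta|G|$.

**The edge $(\zeta,\xi)$ has label $\zeta$ at its left endpoint and label $\zeta^q$ at its right endpoint.**

Item 4 follows by multiplying the local polynomials.

Item 3 is the standard expander argument. Suppose a nonzero codeword has relative weight $\omega$, and its support touches fractions $s_1,s_2$ of the two sides. Then $\omega\ge(1-r_i)s_i$ for $i=1,2$. Together with the expander mixing lemma, this gives
$$\delta\sqrt{s_1s_2}\le\omega\le s_1s_2+\lambda\sqrt{s_1s_2}.$$
Therefore
$$\sqrt{s_1s_2}\ge\delta-\lambda,\qquad \omega\ge\delta(\delta-\lambda).\tag{3}$$
It remains to prove item 2.

### The surface

Identify the $2\times2$ matrices over $\mathbb F_{Q^\ell}$ with $\mathbb F_Q^N$, where $N=4\ell$. From now on, elements of $G$ are viewed as vectors in $\mathbb F_Q^N$, and $\xi^{(q)}$ refers to these coordinates. In particular $(\xi^{(q)})^{(q)}=\xi$.

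Since $\zeta^{-1}=\zeta^Q$, the matrix of left multiplication by $g(\zeta)$ is an $\mathbb F_Q$-affine function of $\zeta\in\mathbb F_{Q^2}$. Every $\mathbb F_Q$-linear functional on $\mathbb F_{Q^2}$ has the form $\zeta\mapsto b\zeta+b^Q\zeta^Q$. So for $\zeta\in\Omega$ this matrix equals $\gamma(\zeta)$, where
$$\gamma(X)=M_0+M_1X+M_1^{(Q)}X^{-1},\qquad M_0\in\mathbb F_Q^{N\times N},\quad M_1\in\mathbb F_{Q^2}^{N\times N}.$$

The entries of $\gamma(X)^2-I$ have exponents in $[-2,2]$ and vanish at the $\Delta>4$ points of $\Omega$. So they are zero. Let $\bar\gamma$ be obtained from $\gamma$ by raising all coefficients to the $q$-th power. Then
$$\gamma^2=\bar\gamma^2=I,\qquad \gamma(X)^{(q)}=\bar\gamma(X^q),\qquad \bar\gamma(X)^{(q)}=\gamma(X^{-q}).\tag{4}$$

Over $R=K[u^{\pm1},v^{\pm1}]$, consider the following system in two vectors $y,z$ of length $N$:
$$y^{(q)}=\bar\gamma(v)\,z,\qquad z^{(q)}=\gamma(u)\,y.\tag{5}$$
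It has the form of Section 2 with $m=2$ and $d=1$, because
$$A=\begin{pmatrix}0&\bar\gamma(v)\\ \gamma(u)&0\end{pmatrix},\qquad A^{-1}=\begin{pmatrix}0&\gamma(u)\\ \bar\gamma(v)&0\end{pmatrix}.$$

Assign to each vertex a curve, and to each edge a point, with coordinates $(u,v,y,z)$ as follows:
$$\begin{aligned}
\text{left vertex }\xi:&\quad \big(X,\ X^q,\ \gamma(X)\xi,\ \xi^{(q)}\big),\\
\text{right vertex }\eta:&\quad \big(X^{-q},\ X,\ \eta,\ \bar\gamma(X)\eta^{(q)}\big),\\
\text{edge }(\zeta,\xi):&\quad \big(\zeta,\ \zeta^q,\ \gamma(\zeta)\xi,\ \xi^{(q)}\big).
\end{aligned}$$
By (4), both kinds of curves satisfy (5). They have degree at most $q$.

The curve of $\xi$ passes through the point of $(\zeta,\xi)$ at $X=\zeta$. The curve of $\eta=\gamma(\zeta)\xi$ passes through the same point at $X=\zeta^q$, since $\zeta^{-Q}=\zeta$ and
$$\bar\gamma(\zeta^q)\eta^{(q)}=(\gamma(\zeta)\eta)^{(q)}=\xi^{(q)}.$$
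So on each curve, the parameter $X$ of an edge is exactly its label at that vertex.

It follows that an element of $B$ evaluates to a codeword of $C_{k_1,k_2}$ if its exponents lie in $[0,k_1-1]$ on every left curve and in $[0,k_2-1]$ on every right curve.

### Counting codewords

There are $|G|$ distinct edge points over each element of $Z=\{(\zeta,\zeta^q):\zeta\in\Omega\}$. Corollary 6 gives $h_1,\dots,h_{|G|}$ whose exponents on every vertex curve lie in $[-D,D]$, with $D=10q$.

The monomial $u^iv^j$ restricts to $X^a$ on left curves and to $X^b$ on right curves, where
$$(a,b)=i(1,-q)+j(q,1).$$
So $u^iv^jh_l$ gives a codeword whenever
$$(a,b)\in[D,\,k_1-1-D]\times[D,\,k_2-1-D].\tag{6}$$

On $Z$ this monomial is the function $\zeta\mapsto\zeta^a$. We have $a\equiv qb\pmod\Delta$, and $q$ is invertible modulo $\Delta$. So distinct lattice points in the rectangle (6) have distinct values $a\in[0,\Delta)$. Their monomials are therefore linearly independent on $Z$.

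To count them, tile the plane by the squares spanned by $(1,-q)$ and $(q,1)$, centred at the lattice points. Each square has area $\Delta$ and extends $(q+1)/2$ from its centre in each coordinate. The squares with centres in (6) thus cover the rectangle obtained by moving each side of (6) inwards by $(q+1)/2$. So the number of lattice points in (6) is at least
$$\frac{(k_1-2D-q-2)_+\,(k_2-2D-q-2)_+}{\Delta}.\tag{7}$$

Since $2D+q+2\le22q$, Corollary 6 yields
$$\dim C_{k_1,k_2}\ \ge\ |G|\,\frac{(k_1-22q)_+(k_2-22q)_+}{\Delta}.$$
Dividing by $n=\Delta|G|$ and using $q<\sqrt\Delta$ proves item 2. ∎

## 4. Proof of Theorem 2

Let $n$ be the number of top faces, and put $k_j=r_j\Delta$. Form a random vertex set $S$ by including each vertex of part $j$ independently with probability $r_j$. For $0\le j\le t$, let $T_j$ be the set of top faces whose vertices in parts $j+1,\dots,t$ all lie in $S$. Then $\mathbb E|T_0|=r_1\cdots r_t\,n$, and $T_t$ contains all top faces.

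For a codimension-one face $\sigma$ missing part $j$, let $Y_\sigma$ count the top faces $\sigma\cup\{v\}$ with $v\in S$. Mark $(k_j-Y_\sigma)_+$ other top faces through $\sigma$. The variable $Y_\sigma$ is binomial with mean $k_j$, so
$$\mathbb E(k_j-Y_\sigma)_+=\tfrac12\mathbb E|Y_\sigma-k_j|\le\tfrac12\sqrt{\operatorname{Var}Y_\sigma}\le\tfrac14\sqrt\Delta .$$
There are $tn/\Delta$ faces $\sigma$. So for some $S$, the faces in $T_0$ and the marked faces number at most $\big(r_1\cdots r_t+t/(4\sqrt\Delta)\big)n$ in total.

Suppose a codeword vanishes on all these faces. We show by induction that it vanishes on each $T_j$. Take a face in $T_j$ and delete its vertex in part $j$, obtaining $\sigma$. The $Y_\sigma$ faces $\sigma\cup\{v\}$ with $v\in S$ lie in $T_{j-1}$. With the marked faces, they give at least $k_j$ zeros of the local word at $\sigma$. By the MDS property, that local word is zero.

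Thus the codeword is zero, and the dimension is at most the number of chosen faces. ∎

## 5. Coset complexes

*Proof of Theorem 3.* Put $\beta_i(x)=\gamma_i(\varphi^{-i}x)$. We first work on the larger set $E=\mathbb F_Q^t\times G$.

An *$i$-line* in $E$ is obtained by fixing $\eta\in G$ and the coordinates $a_j$ for $j\ne i$, and taking the elements $(a,\beta_i(a_i)\eta)$ as $a_i$ varies. Let $\widetilde C$ be the space of functions on $E$ that have degree less than $k$ in $a_i$ on every $i$-line, for every $i$.

**The cover.** For $i,s\in\mathbb Z/t$, define a polynomial matrix $\Gamma_{i,s}(X)$ as follows. Apply $\varphi^s$ to the coefficients of $\gamma_i$, then substitute $X^{q^j}$ for $X$, where $j\in\{0,\dots,t-1\}$ represents $s-i$. Then
$$\Gamma_{i,s}(x)=\varphi^s(\beta_i(x))\qquad\text{for }x\in\mathbb F_Q,\tag{8}$$
$$\Gamma_{i,s-1}(X)^{(q)}=\Gamma_{i,s}(X)\qquad\text{for }s\ne i.\tag{9}$$

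Over $R=K[u_1,\dots,u_t]$, consider the following system in $t$ unknown $N\times N$ matrices $w_s$:
$$\Gamma_{s,s}(u_s)\,w_{s-1}^{(q)}=\Gamma_{s+1,s}(u_{s+1})\,w_s\qquad(s\in\mathbb Z/t).\tag{10}$$
Solving for $w_{s-1}^{(q)}$ puts it in the form of Section 2. The matrix $A$ is block-cyclic, and $A^{\pm1}$ have degree at most $d(q^{t-1}+1)$.

Assign to $(a,\xi)\in E$ the point
$$u=a,\qquad w_s=\Gamma_{s+1,s}(a_{s+1})^{-1}\varphi^s(\xi).$$
By (8), both sides of (10) equal $\varphi^s(\xi)$. This gives $|G|$ distinct points over each $a\in\mathbb F_Q^t$.

**The curves.** Given an $i$-line, put $u_i=X$ and $u_j=a_j$ for $j\neq i$, and set
$$\xi_s=\Gamma_{i,s}(X)\,\varphi^s(\eta),\qquad w_s=\Gamma_{s+1,s}(u_{s+1})^{-1}\xi_s .$$
The right side of (10) is $\xi_s$. We check that the left side is too.

* If $s\ne i$, then $u_s\in\mathbb F_Q$. By (8) the left side is $\xi_{s-1}^{(q)}$, which equals $\xi_s$ by (9).
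* If $s=i$, then $w_{i-1}=\varphi^{i-1}(\eta)$. The left side is $\Gamma_{i,i}(X)\varphi^i(\eta)=\xi_i$.

So this is a curve of degree at most $1$. By (8), at $X=a_i$ it passes through the point assigned to $(a,\beta_i(a_i)\eta)$.

Corollary 6 now applies with
$$D=t\big(3d(q^{t-1}+1)+2\big)\le5td\,q^{t-1}.$$
Multiply the resulting $h_l$ by the monomials in $u$ of individual degrees less than $k-D$. These monomials are independent on $\mathbb F_Q^t$, and the products lie in $\widetilde C$. Hence
$$\dim\widetilde C\ge|G|\,(k-D)_+^t.$$

**Descent to $G$.** The group $\mathbb F_Q^t$ acts on $E$ by translating the first factor. Since each $\beta_i$ is a homomorphism, a translation maps $i$-lines to $i$-lines and only shifts their parameter. So it preserves $\widetilde C$. The invariant words are exactly the code in the theorem.

In characteristic $p$, an operator $T$ with $T^p=I$ satisfies $(T-I)^p=0$. Its fixed space therefore has at least a $1/p$ fraction of the dimension. Apply this successively to the commuting translations in an $\mathbb F_p$-basis of $\mathbb F_Q^t$. The invariant words have dimension at least
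$$Q^{-t}\dim\widetilde C\ \ge\ |G|\,(r-5td/q)_+^t.\qquad∎$$

We now apply this to the infinite family of 3-partite complexes in [DLZ], which are variants of the Kaufman–Oppenheim complexes [KO]. We use the following facts from [DLZ]. The triangles are the elements of $G=\mathrm{SL}_3(\mathbb F_{Q^\ell})$. The triangles through an edge form a coset of one of the three groups
$$\{I+x\theta E_{i,i+1}:x\in\mathbb F_Q\},\qquad i\in\mathbb Z/3,$$
where $\theta$ is a primitive element. The bipartite vertex links and the 1-skeleton are regular, with normalized second eigenvalue at most $\lambda'=1/(\sqrt Q-1)$.

**Corollary 7.** Let $Q=q^3$ with $q\ge3$. On each edge of type $i$ of these complexes, impose the RS code of rate $r$ in the coordinate $x^{q^i}$. The rate $\mathcal R$ of the resulting code satisfies
$$(r-15Q^{-1/3})_+^3\ \le\ \mathcal R\ \le\ r^3+\tfrac34Q^{-1/2}.$$
If $\delta=1-r>2\lambda'$, its relative distance is at least $\delta(\delta-\lambda')(\delta-2\lambda')$.

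*Proof.* View $G$ inside $\mathrm{GL}_{3\ell}(\mathbb F_Q)$, and apply Theorem 3 with $t=3$ and $d=1$. Inversion interchanges left and right cosets and only changes $x$ to $-x$, so either convention works. Theorem 2 gives the upper bound.

The distance argument is that of [DLZ]. Let $S$ be the set of vertices at which a given nonzero codeword has a nonzero view. Apply (3) in the link of $v\in S$. The view at $v$ has relative weight at least $\delta(\delta-\lambda')$, and at least a $\delta-\lambda'$ fraction of the neighbours of $v$ lie in $S$. Expansion of the 1-skeleton then gives $S$ density at least $\delta-2\lambda'$. Averaging the weights of the views finishes the proof. ∎

## 6. Proof of Theorem 4

Keep the notation of Section 3. Let $C'_k$ be defined like $C_k$, but with right multiplication by $g(\zeta)$. Its graph is isomorphic to the original one by inversion.

Define $L_k$ to consist of the functions $f(\zeta,\zeta',\xi)$ on $\Omega\times\Omega\times G$ such that every slice with $\zeta'$ fixed lies in $C_k$, and every slice with $\zeta$ fixed lies in $C'_k$. The multiplication property is immediate.

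**Distance.** A nonzero codeword is nonzero on some set with $\zeta$ and $\xi$ fixed, where it is an RS word in $\zeta'$. So at least a $1-r$ fraction of the slices with $\zeta'$ fixed are nonzero. By (3), each has relative weight at least $(1-r)(1-r-\lambda)$.

**Rate.** Let $\gamma'(X)$ be the Laurent matrix for right multiplication. It also satisfies (4). The matrices $\gamma(u)$ and $\gamma'(u')$ commute on $\Omega^2$ and have exponents in $[-1,1]$, so they commute identically. Consider the system
$$y^{(q)}=\bar\gamma(v)\bar\gamma'(v')\,z,\qquad z^{(q)}=\gamma(u)\gamma'(u')\,y,$$
which has $m=4$ and $d=2$. Assign to $(\zeta,\zeta',\xi)$ the point
$$(u,v,u',v')=(\zeta,\zeta^q,\zeta',\zeta'^{\,q}),\qquad y=\gamma(\zeta)\gamma'(\zeta')\xi,\qquad z=\xi^{(q)}.$$

Fixing $(u',v')=(\zeta',\zeta'^{\,q})$ and substituting $y=\gamma'(\zeta')y_0$ turns this system into (5), and the points of that slice into the edge points of Section 3. The same holds with the two pairs of variables interchanged. So every RS constraint lies on a curve of degree at most $q$.

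Apply Corollary 6, now with $D=32q$. Use the monomials $u^iv^ju'^{\,i'}v'^{\,j'}$ for which both $(i,j)$ and $(i',j')$ satisfy (6). They are independent on the base points, and (7) gives
$$\dim L_k\ge|G|\,(k-66q)_+^4/\Delta^2.$$
Dividing by the length $\Delta^2|G|$ gives the stated rate.

**The test.** We follow the local-correction strategy of [DELLM]. View $(\zeta,\zeta',\xi)$ as a square whose corners
$$\xi,\qquad g(\zeta)\xi,\qquad \xi g(\zeta'),\qquad g(\zeta)\xi g(\zeta')$$
lie in four separate copies of $G$. The squares at a vertex form a $\Delta\times\Delta$ array indexed by $(\zeta,\zeta')$. Each row and each column is shared with one of the vertex's $2\Delta$ neighbours.

A word lies in $L_k$ exactly when each of these arrays lies in $\mathrm{RS}_k\otimes\mathrm{RS}_k$, with respect to the labels above. The test checks this at a uniformly random vertex.

We use the bivariate testing theorem of Polishchuk and Spielman [PS]: *suppose one $\Delta\times\Delta$ array has rows in $\mathrm{RS}_k$, another has columns in $\mathrm{RS}_k$, and they disagree on less than an $\epsilon^2$ fraction of entries, where $\Delta>2\epsilon\Delta+2(k-1)$. Then some tensor codeword agrees with both outside a $2\epsilon^2$ fraction of entries.*

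Put $\kappa=2/\beta^2\ge8$. The theorem has the following consequence.

$(\ast)$ If two such arrays disagree on a fraction $\mu$ of entries, then some tensor codeword differs from at most $\kappa\mu\Delta$ of the given rows and columns in total.

Indeed, this is trivial for $\mu\ge\beta^2$. For $\mu<\beta^2$, let $\epsilon^2$ decrease to $\mu$. Distinct RS words differ in at least $\Delta/2$ places, so at most $4\mu\Delta$ rows and $4\mu\Delta$ columns differ.

**Soundness.** Suppose $f$ is rejected with probability $\rho$. Give each vertex a tensor codeword: its view of $f$ if it passes the test, and zero otherwise. Call an edge *disputed* if the words at its endpoints differ on their shared row or column. Initially at most $8\Delta\rho|G|$ edges are disputed.

As long as possible, change the word at one vertex so as to reduce the number of disputed edges. This stops after at most $8\Delta\rho|G|$ steps. At the end, let $\Delta\,a(x)$ be the number of disputed edges at the vertex $x$.

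The neighbours of $x$ propose rows and columns for its array. If the two proposals for a square disagree, then one of the two edges of that square not containing $x$ is disputed. So the proposals disagree on at most a $\Delta^{-1}\sum_{x'\sim x}a(x')$ fraction of entries. By $(\ast)$ and local minimality,
$$a\le\kappa(M+M')a\quad\text{pointwise},$$
where $M$ and $M'$ are the normalized adjacency operators of the two kinds of edges.

Each operator comes from two disjoint copies of our Ramanujan graph. By the spectral bound and Cauchy–Schwarz,
$$\|a\|_2^2\le2\kappa\Big(\lambda\|a\|_2^2+\frac{\|a\|_1^2}{|G|}\Big)\le2\kappa\Big(\lambda+\frac{|\operatorname{supp}a|}{|G|}\Big)\|a\|_2^2 .$$
The hypothesis on $\Delta$ gives $\lambda\le1/(4\kappa)$. So if $a\ne0$, its support has size at least $|G|/(4\kappa)$, and at least $|G|/(8\kappa)$ edges are disputed.

If $\rho<1/(64\kappa\Delta)$, there are too few disputed edges for this, so $a=0$. The local words then define a codeword of $L_k$. It agrees with $f$ on all squares at any vertex that passed the test and was never changed. Counting such vertices in one copy of $G$ gives $\operatorname{dist}(f,L_k)\le(4+8\Delta)\rho$.

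In all cases, therefore,
$$\rho\ \ge\ \frac{\operatorname{dist}(f,L_k)}{64\kappa\Delta}\ =\ \frac{\beta^2}{128\Delta}\operatorname{dist}(f,L_k).\qquad∎$$
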